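\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}

\begin{document}
\title[Favourite sites]{Favourite sites of asymptotically stable random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A site is a favourite of a random walk if no other site has been visited more often. Erd\H os and R\'ev\'esz conjectured that the number of sites which have been favourites of the simple random walk by time $n$ is bounded by a power of $\log n$. We prove this, with any exponent larger than $3$, for every centred integer-valued walk attracted to a stable law of index $\alpha\in(1,2]$. For the same walks we find the critical logarithmic exponent in the rate at which the favourites escape to infinity. No symmetry is assumed. The proofs combine Kac's moment formula for the walk killed at the origin with a change of measure on its excursions.
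\end{abstract}
\keywords{Random walk, local time, favourite site, Kac's moment formula}
\subjclass{Primary 60G50; Secondary 60J55, 60F15}
\maketitle

\section{Introduction}
Consider an integer-valued random walk $\{S_n\}$ with $S_0=0$ and independent steps distributed as $X$. Throughout, $\e X=0$ and the support of $X$ generates the group $\mathbb Z$. We write $X\in\mathcal D(\alpha,\beta)$, where $1<\alpha\le2$ and $|\beta|\le1$, if $S_n/c(n)$ converges weakly to the law with characteristic function
$$
\exp\Big\{-|t|^\alpha\Big(1-i\beta\,\mathrm{sgn}(t)\tan\frac{\pi\alpha}2\Big)\Big\}
$$
for some continuous increasing function $c$, regularly varying with index $1/\alpha$. This covers all such walks with finite variance, and then $c(n)$ is a multiple of $\sqrt n$. Put
$$
L(n,x)=\sum_{j=0}^nI(S_j=x),\qquad L^*(n)=\max_xL(n,x).
$$
The \emph{favourite sites} at time $n$ are the elements of $F_n=\{x:L(n,x)=L^*(n)\}$. Our first result bounds the number of sites that have been favourites so far,
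$$
A_n:=|F_0\cup F_1\cup\dots\cup F_n|.
$$

\begin{theorem}\label{T1}
If $X\in\mathcal D(\alpha,\beta)$ then, for every $\varepsilon>0$, almost surely
$$
A_n\le(\log n)^{3+\varepsilon}\quad\text{for all large }n.
$$
\end{theorem}

The second result concerns their distance from the origin, $d_n:=\min_{x\in F_n}|x|$.

\begin{theorem}\label{T2}
If $X\in\mathcal D(\alpha,\beta)$ then, almost surely,
$$
\liminf_{n\to\infty}\frac{(\log n)^\gamma\,d_n}{c(n)}=
\begin{cases}\infty,&\gamma>1,\\0,&\gamma\le1.\end{cases}
$$
\end{theorem}

\begin{corollary}\label{C3}
If $X\in\mathcal D(\alpha,\beta)$ and $\varepsilon>0$ then, almost surely,
$$
\liminf_{n\to\infty}\frac{A_n\log\log n}{\log n}>0,
$$
and for all large $N$ at most $(\log N)^{3+\varepsilon}$ sites of $[-N,N]$ are ever favourites.
\end{corollary}

Thus $A_n$ lies between two powers of $\log n$. We do not determine the exact power.

The study of favourite sites goes back to Erd\H os and R\'ev\'esz \cite{ER}. One of their problems, recorded in \cite{Revesz} and in the survey \cite{ST}, is the conjecture that the simple random walk satisfies $A_n\le(\log n)^C$ eventually, for some constant $C$. Theorem \ref{T1} confirms it, and we know of no earlier proof even for that walk. Their problem on \emph{simultaneous} favourites was solved by T\'oth \cite{Toth} and by Ding and Shen \cite{DS}: for the simple random walk $\limsup|F_n|=3$. This bounds $A_n$ only by a multiple of $L^*(n)$, which is of order $\sqrt n$.

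Bass and Griffin \cite{BG} discovered that the favourites of the simple random walk and of Brownian motion are transient, and placed the critical value of $\gamma$ in $[1,11]$. That it equals $1$ for these two processes is due to Lifshits and Shi \cite{LS} and Bass \cite{Bass}. Bass, Eisenbaum and Shi \cite{BES} treated symmetric stable processes and obtained the infinite limit for $\gamma>9/(\alpha-1)$. Transience for other symmetric processes was proved in \cite{Marcus,EK}. These papers rely on the Ray--Knight theorems or on Gaussian isomorphisms, and so need either nearest-neighbour motion or symmetry. As far as we know, for $\alpha<2$ the critical exponent was unknown even in the symmetric case, and transience itself was open without symmetry.

Our starting point is the method by which Denisov and Wachtel \cite{DW} proved a second Ray--Knight theorem for this class of walks. They write the local time field as a sum over independent excursions, and obtain the mixed moments for one excursion from the Green function of the killed walk by Kac's formula \cite{DK}. We do the same for differences of local times. This controls, on all spatial scales at once, how quickly a site can lose its lead. We then offset the loss by adding short excursions, which changes the law of the field only slightly. As a result, the probability that a site leads at \emph{some} level is comparable, up to logarithms, with the probability that it leads at a \emph{given} level. The latter probabilities sum to one, because exactly one site is the first to reach a given level. Two ingredients have Gaussian precedents. Molchan \cite{Molchan} used the location of the maximum to estimate persistence probabilities, and Aurzada and Dereich \cite{AD} compared such probabilities by a change of measure and H\"older's inequality.

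\section{Moments and fluctuations of local times of excursions}
We write $f\lesssim g$ if $f\le Cg$, where $C$ depends only on the law of $X$ and on the fixed parameters $p,\varepsilon,\eta$. We write $f\asymp g$ if also $g\lesssim f$. Fix a continuous strictly increasing function $\rho$ on $[1,\infty)$ with $\rho(1)=1$ and $\rho(t)\sim c^{-1}(t)/t$. It varies regularly with index $\alpha-1$. With $\kappa:=(\alpha-1)/2$, Potter's bounds give
\begin{equation}\label{potter}
(t/s)^\kappa\lesssim\rho(t)/\rho(s)\lesssim(t/s)^{3/2},\qquad1\le s\le t.
\end{equation}
Since $\e|S_n|\lesssim c(n)$ (see \cite[Lemma 5.2.2]{IL}), Doob's inequality gives
\begin{equation}\label{doob}
\pr\Big(\max_{j\le n}|S_j|\ge uc(n)\Big)\lesssim1/u,\qquad u>0.
\end{equation}

Let $\nu$ be the law of the excursion $\omega=(S_0,\dots,S_{T-1})$, where $T$ is the time of the first return to $0$. We write $\nu(f)$ for $\int f\,d\nu$. Let $|\omega|=\max_{j<T}|S_j|$, and let $\xi(y)=\xi(\omega,y)$ be the number of visits of $\omega$ to $y$, so that $\xi(0)=1$. The walk is recurrent and the counting measure is invariant. Hence
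\begin{equation}\label{mean}
\nu(\xi(y))=1,\qquad y\in\mathbb Z.
\end{equation}
For $y,z\ne0$ let $g(y,z)$ be the mean number of visits to $z$ by the walk started at $y$ and killed at $0$. If $a$ is the potential kernel and $\chi(\theta)=\e e^{i\theta X}$ then, by \cite[Sections 28--29]{Spitzer},
\begin{align}
g(y,z)&=a(y)+a(-z)-a(y-z),\label{green}\\
R(y):=g(y,y)&=\frac1\pi\int_{-\pi}^\pi(1-\cos y\theta)\,\mathrm{Re}\frac1{1-\chi(\theta)}\,d\theta.\label{fourier}
\end{align}
By \eqref{mean} and the Markov property, $\nu(\xi(y)>0)=1/R(y)$.

\begin{proposition}\label{P4}
For $y\ne0$ and $t\ge1$,
$$
R(y)\asymp\rho(|y|),\qquad\nu(|\omega|\ge t)\lesssim1/\rho(t).
$$
\end{proposition}
\begin{proof}
Convergence to the stable law means that $(1-\chi(\theta))c^{-1}(1/|\theta|)$ tends to $1\mp i\beta\tan(\pi\alpha/2)$ as $\theta\to0\pm$. Therefore $\mathrm{Re}(1-\chi(\theta))^{-1}\asymp\rho(1/|\theta|)/|\theta|$ for $0<|\theta|\le1$. For $1\le|\theta|\le\pi$ this real part is positive and bounded. The upper bound on $R(y)$ follows from \eqref{fourier}, \eqref{potter} and $1-\cos y\theta\le\min\{2,y^2\theta^2\}$. For the lower bound, keep only the range $1/2\le|y|\theta\le1$.

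Let $G_t$ be the Green function of the walk killed on leaving $(-t,t)$. For $|y|<t$,
$$
G_t(0,y)\le G_t(y,y)\le G_{2t}(0,0)=1/\nu(|\omega|\ge2t).
$$
The sum of the left hand side over $y$ is the mean exit time from $(-t,t)$. By \eqref{doob}, this is $\gtrsim t\rho(t)$. The second claim follows.
\end{proof}

\begin{proposition}\label{P5}
For all integers $p\ge2$ and all distinct $y,z\in[-t,t]$, where $t\ge1$,
$$
\nu\big(|\xi(y)-\xi(z)|^p\big)\lesssim\rho(|y-z|)^{p/2}\rho(t)^{p/2-1}.
$$
\end{proposition}
\begin{proof}
By the Cauchy--Schwarz inequality it suffices to consider even $p$. Give the visits independent standard exponential durations, and let $\tilde\xi(y)$ be the total time spent at $y$. Its conditional mean given $\omega$ is $\xi(y)$, so by Jensen's inequality we may replace $\xi$ by $\tilde\xi$ at nonzero sites. In view of \eqref{mean}, Kac's moment formula reads
\begin{equation}\label{kac}
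\nu\Big(\prod_{i=1}^p\tilde\xi(y_i)\Big)=\sum_\sigma\prod_{i=1}^{p-1}g(y_{\sigma(i)},y_{\sigma(i+1)}),\qquad y_1,\dots,y_p\ne0,
\end{equation}
where $\sigma$ runs over the permutations of $\{1,\dots,p\}$. In particular, $\nu(|\xi(y)-1|^p)\le1+p!R(y)^{p-1}$. This settles the case where one of the sites is $0$.

Now let $y,z\ne0$. Let $\Gamma$ be the $2\times2$ matrix obtained by restricting $g$ to $\{y,z\}$, and let $J=\mathrm{diag}(1,-1)$. By \eqref{kac},
$$
\nu\big((\tilde\xi(y)-\tilde\xi(z))^p\big)=p!\,m_p,\qquad m_p:=\mathbf 1^\top(J\Gamma)^{p-1}J\mathbf 1.
$$
Here $m_1=0$ and, by \eqref{green}, $m_2=R(y-z)$. The Cayley--Hamilton theorem gives
\begin{equation}\label{rec}
m_{j+2}=(R(y)-R(z))\,m_{j+1}+(\det\Gamma)\,m_j,\qquad j\ge1.
\end{equation}
We have $g(y,z)\le R(z)$ and $g(z,y)\le R(y)$. The same bounds for the walk $\{-S_n\}$ show that both $g(y,z)$ and $g(z,y)$ are at most $\min\{R(y),R(z)\}$. The nonnegative numbers $R(y)-g(z,y)$ and $R(z)-g(y,z)$ have sum $R(y-z)$. Consequently,
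$$
|R(y)-R(z)|\le R(y-z),\qquad0\le\det\Gamma\le R(y-z)\max\{R(y),R(z)\}.
$$
With $Q^2=\rho(|y-z|)\rho(t)$, the coefficients in \eqref{rec} are therefore $O(Q)$ and $O(Q^2)$. Induction yields $|m_p|\lesssim\rho(|y-z|)Q^{p-2}$, as required.
\end{proof}

For a finite point configuration $\Pi$ of excursions put
$$
Z(\Pi,y):=\sum_{\omega\in\Pi}(1-\xi(\omega,y)).
$$
This is the lead over the site $y$ which these excursions give to the origin.

\begin{corollary}\label{C6}
Let $\Pi$ be a Poisson process with intensity $f\,d\nu$, where $0\le f\le U$. If $t\ge1$ and $\rho(t)\le U$ then, for every even $p>2/\kappa$,
$$
\e\max_{|y|\le t}|Z(\Pi,y)-\e Z(\Pi,y)|^p\lesssim(U\rho(t))^{p/2}.
$$
\end{corollary}
\begin{proof}
Write $\bar Z(y)=Z(\Pi,y)-\e Z(\Pi,y)$. For $j\ge2$, the $j$th cumulant of $\bar Z(y)-\bar Z(z)$ equals $\nu(f\cdot(\xi(z)-\xi(y))^j)$. By Proposition \ref{P5} and $\rho(t)\le U$, its modulus is $\lesssim(U\rho(|y-z|))^{j/2}$. Hence
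$$
\|\bar Z(y)-\bar Z(z)\|_p\lesssim(U\rho(|y-z|))^{1/2}.
$$
Join $0$ to $y$ according to the binary expansion of $|y|$. Each length $2^i\le t$ is used at most once, and there are $O(t/2^i)$ possible steps of that length. Since $\bar Z(0)=0$,
$$
\Big\|\max_{|y|\le t}|\bar Z(y)|\Big\|_p\lesssim\sum_{1\le2^i\le t}(t/2^i)^{1/p}(U\rho(2^i))^{1/2}\lesssim(U\rho(t))^{1/2}.
$$
The last step uses \eqref{potter} and $1/p<\kappa/2$.
\end{proof}

Let excursions with law $\nu$ arrive at the times of a Poisson process of rate one. Let $\Pi_s$ consist of those that have arrived by time $s$, and put $Z_s(y)=Z(\Pi_s,y)$. The next proposition is the main step. It replaces an exceptional time by a short list of deterministic times.

\begin{proposition}\label{P7}
For every $\varepsilon\in(0,1]$ there is $k_0$ with the following property. Let $k\ge k_0$, $r>0$ and $m\in\{1,2,4,\dots\}$ satisfy
\begin{equation}\label{cond}
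k^4\rho(m)\le r\le e^k\rho(m).
\end{equation}
Put $w=rk^{-2-\varepsilon}$ and $h=\sqrt{w\rho(m)}$. Then there is a set $\mathcal S\subset[r,9r]$ with $|\mathcal S|\lesssim k^{2+\varepsilon}$ such that, for every random function $b$ independent of $\{\Pi_s\}$,
\begin{multline*}
\pr\Big(\inf_{|y|\ge m}(b(y)+Z_s(y))\ge-h\text{ for some }s\in[r,8r]\Big)\\
\lesssim\sum_{s\in\mathcal S}\pr\Big(\inf_{|y|\ge m}(b(y)+Z_s(y))\ge1\Big)^{1-1/k}.
\end{multline*}
\end{proposition}
\begin{proof}
By conditioning and Jensen's inequality we may assume that $b$ is deterministic. Let $B$ be the set of configurations $\Pi$ with $b(y)+Z(\Pi,y)\ge1$ for all $|y|\ge m$.

\emph{The added excursions.} Put $\lambda=k^{\varepsilon/2}$, so that $\lambda^2w=r/k^2$. Write $m=2^{i_0}$, and let $i_1$ be the largest $i$ with $\rho(2^i)\le w$. By \eqref{cond} we have $w\ge k\rho(m)$. Together with \eqref{potter} and \eqref{cond} this gives
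$$
\rho(2^{i_1})\asymp w,\qquad0\le i_1-i_0\lesssim k,\qquad h^2\ge k.
$$
From now on $i$ ranges over $i_0,\dots,i_1$. Set $u_i=\lambda\sqrt{w\rho(2^i)}$. By \eqref{potter},
\begin{equation}\label{geom}
\sum_{i\le j}u_i\lesssim u_j\le\lambda w,\qquad i_0\le j\le i_1.
\end{equation}

Fix an excursion $\omega_0$ of minimal duration among those of positive probability. It visits each site of its range $K$ exactly once. The cyclic shifts of its steps produce $|K|$ different excursions, with ranges $K-x$, $x\in K$. Each of them has probability $q:=\nu(\{\omega_0\})$. Let $\psi$ be the indicator of this set of excursions. Every $y\ne0$ is missed by $K-\max K$ or by $K-\min K$, and so
\begin{equation}\label{drift1}
\nu\big(\psi\cdot(1-\xi(y))\big)\ge q,\qquad y\ne0.
\end{equation}
Next, $\xi(y)=0$ when $|\omega|<t\le|y|$. Combining this with \eqref{mean}, we get
\begin{equation}\label{drift2}
\nu\big(1-\xi(y);\,|\omega|<t\big)\ge I(|y|\ge t)-\nu(|\omega|\ge t).
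\end{equation}
Proposition \ref{P4} and \eqref{potter} show that
$$
\sum_iu_i\,\nu(|\omega|\ge2^i)+w\,\nu(|\omega|\ge2^{i_1})\lesssim\lambda\sqrt w.
$$
Let $v$ be the left hand side divided by $q$. Let $\Pi'$ be a Poisson process, independent of $\{\Pi_s\}$, with intensity $f\,d\nu$, where
$$
f(\omega)=v\psi(\omega)+\sum_iu_iI(|\omega|<2^i).
$$
If $k_0$ is large then $f$ vanishes for $|\omega|\ge2^{i_1}$.

\emph{The lead survives one window.} Fix $s_0\in[r,8r]$. Let $\sigma$ be the first $s\ge s_0$ at which $b(y)+Z_s(y)\ge-h$ for all $|y|\ge m$. We claim that
\begin{equation}\label{window}
\pr(\sigma\le s_0+w)\lesssim\pr(\Pi_{s_0+w}+\Pi'\in B).
\end{equation}
Condition on the past up to the stopping time $\sigma$, and assume that $w':=s_0+w-\sigma\ge0$. With probability at least $\exp\{-w\nu(|\omega|\ge2^{i_1})\}\gtrsim1$, no excursion with $|\omega|\ge2^{i_1}$ arrives during $(\sigma,s_0+w]$. Condition on this as well. Then $\Pi^*:=\Pi_{s_0+w}-\Pi_\sigma+\Pi'$ is a Poisson process whose intensity has density $f+w'I(|\omega|<2^{i_1})$ with respect to $\nu$. By \eqref{geom}, this density is bounded by some $U\asymp\lambda w$. By \eqref{drift1}, \eqref{drift2} and the choice of $v$,
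$$
\e Z(\Pi^*,y)\ge u_i\quad\text{for }|y|\ge2^i.
$$
Corollary \ref{C6} with $t=2^{i+1}$ now gives
$$
\pr\Big(\min_{2^i\le|y|\le2^{i+1}}Z(\Pi^*,y)<\frac{u_i}2\Big)\lesssim\frac{(U\rho(2^{i+1}))^{p/2}}{u_i^p}\lesssim\lambda^{-p/2}=k^{-p\varepsilon/4}.
$$
Fix an even $p>\max\{2/\kappa,4/\varepsilon\}$. For large $k_0$, the sum of these probabilities over $i$ is at most $1/2$. Moreover, $Z(\Pi^*,y)$ does not depend on $y$ for $|y|\ge2^{i_1}$. Thus, with conditional probability at least $1/2$,
$$
Z(\Pi^*,y)\ge u_{i_0}/2=\lambda h/2\ge h+1\quad\text{for all }|y|\ge m.
$$
On this event $\Pi_\sigma+\Pi^*\in B$, which proves \eqref{window}.

\emph{Change of measure.} The Poisson process $\Pi_{s_0+w}+\Pi'$ has intensity $(s+\varphi)\,d\nu$, where
$$
s=s_0+w+\sum_iu_i,\qquad\varphi(\omega)=v\psi(\omega)-\sum_iu_iI(|\omega|\ge2^i).
$$
By \eqref{geom}, for large $k_0$ we have $s\in[r,9r]$ and $k|\varphi|\le s$. By \eqref{geom} and Proposition \ref{P4},
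$$
\nu(\varphi^2)\lesssim v^2+\sum_iu_i^2\,\nu(|\omega|\ge2^i)\lesssim k\lambda^2w=r/k.
$$
The density of the law of $\Pi_{s_0+w}+\Pi'$ with respect to that of $\Pi_s$ is
$$
\Lambda(\Pi)=e^{-\nu(\varphi)}\prod_{\omega\in\Pi}(1+\varphi(\omega)/s).
$$
Since $(1+x)^k-1-kx\le k^2x^2$ for $k|x|\le1$,
$$
\log\e\Lambda(\Pi_s)^k=s\,\nu\big((1+\varphi/s)^k-1-k\varphi/s\big)\le k^2\nu(\varphi^2)/s\lesssim k.
$$
H\"older's inequality and \eqref{window} therefore give
$$
\pr(\sigma\le s_0+w)\lesssim\pr(\Pi_s\in B)^{1-1/k}.
$$
Finally, cover $[r,8r]$ by $O(k^{2+\varepsilon})$ windows $[s_0,s_0+w]$, and let $\mathcal S$ consist of the corresponding values of $s$. These values do not depend on $b$.
\end{proof}

\section{Proof of Theorem \ref{T1}}
Let $\tau_j^x$ be the time of the $j$th visit to $x$, and let $\{N_s\}$ be a Poisson process of rate one, independent of the walk. Let $\Pi^x_s$ consist of the first $N_s$ excursions from $x$, translated by $-x$, and put $b_x(y)=1-L(\tau_1^x,x+y)$. Then $\{\Pi_s^x\}$ is a copy of $\{\Pi_s\}$, independent of $b_x$. With $j=N_s+1$ we have
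\begin{equation}\label{lead}
L(\tau_j^x,x)-L(\tau_j^x,x+y)=b_x(y)+Z(\Pi^x_s,y),\qquad y\ne0.
\end{equation}

Fix $j$ and $m$, and consider the sites $x$ such that $L(\tau^x_j,x+y)<j$ for all $|y|\ge m$. Any two of them are at distance less than $m$, for otherwise the one that reaches level $j$ later would violate the condition. So there are at most $m$ such sites. By \eqref{lead}, the probabilities
$$
p_x(s,m):=\pr\Big(\inf_{|y|\ge m}\big(b_x(y)+Z(\Pi_s^x,y)\big)\ge1\Big)
$$
satisfy
\begin{equation}\label{count}
\sum_{x\in\mathbb Z}p_x(s,m)\le m,\qquad s>0.
\end{equation}

For large integers $r$ the event $E_r=\{N_r\le2r,\ N_{8r}\ge7r\}$ has probability at least $1/2$. On $E_r$, every integer in $[2r,7r]$ equals $N_s$ for some $s\in[r,8r]$. Let $\mathcal A_r$ be the set of sites $x$ which are favourites at time $\tau_j^x$ for some $j\in(3r,6r]$. The event $E_r$ is independent of the walk. Hence \eqref{lead} and Proposition \ref{P7}, with $m=1$ and $k=\log r$, give
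$$
\pr(x\in\mathcal A_r)\le2\pr(x\in\mathcal A_r,\,E_r)\lesssim\sum_{s\in\mathcal S}p_x(s,1)^{1-1/k}.
$$
Put $D=r^{2/\kappa}$. By H\"older's inequality and \eqref{count},
$$
\sum_{|x|\le D}p_x(s,1)^{1-1/k}\le(2D+1)^{1/k}\lesssim1.
$$
Consequently,
\begin{equation}\label{block}
\e\big|\mathcal A_r\cap[-D,D]\big|\lesssim(\log r)^{2+\varepsilon}.
\end{equation}

When a site is a favourite at level $j$, the origin has been visited at most $j$ times. So every $x\in\mathcal A_r$ is visited during the first $6r$ excursions from $0$. In particular, $\mathcal A_r$ is finite and, by Proposition \ref{P4},
$$
\pr(\mathcal A_r\not\subset[-D,D])\lesssim r/\rho(D)\lesssim1/r.
$$
Taking $r=2^i$, we conclude from \eqref{block} and the Borel--Cantelli lemma that
$$
W:=\sum_{i\ge1}i^{-3-2\varepsilon}|\mathcal A_{2^i}|<\infty\quad\text{a.s.}
$$
If $x\in F_t$ for some $t\le n$, then $x$ was already a favourite at time $\tau_j^x$, where $j=L(t,x)\le n+1$. Only finitely many sites arise from $j\le6$. All the others belong to some $\mathcal A_{2^i}$ with $1\le i\le\log_2n$. Thus $A_n\le O(1)+W(\log_2n)^{3+2\varepsilon}$ almost surely. Since $\varepsilon$ is arbitrary, Theorem \ref{T1} follows.

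\section{Proof of Theorem \ref{T2}}
We first bound the probability that a favourite comes close to the origin while $L^*$ doubles.

\begin{proposition}\label{P8}
Fix $\eta\in(0,1/5)$. Let $r$ be a large integer and $\ell=\rho^{-1}(r)$. For all sufficiently small $\delta$, uniformly in $r$ subject to $\delta\ell\ge1$,
$$
\pr\big(3r<L^*(n)\le6r\text{ and }d_n\le\delta\ell\text{ for some }n\big)\lesssim\delta^{1-5\eta}.
$$
\end{proposition}
\begin{proof}
Call this event $H$, and take $\Pi_s=\Pi^0_s$. We use Proposition \ref{P7} with $\varepsilon=1$, $k=3\log(1/\delta)$, and $m$ the power of two in $[\delta^{1-\eta}\ell,2\delta^{1-\eta}\ell)$. For small $\delta$, condition \eqref{cond} follows from \eqref{potter}, and $2\le h\le r/2$. Let
$$
G=\big\{|Z_s(y)|\le h/2\text{ for all }s\le8r,\ |y|\le\delta\ell\big\}.
$$
By \eqref{mean}, each $Z_s(y)$ is a martingale in $s$. Doob's inequality and Corollary \ref{C6}, with $p$ large, give
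$$
\pr(G^c)\lesssim\Big(\frac{r\rho(\delta\ell)}{h^2}\Big)^{p/2}\lesssim(k^3\delta^{\kappa\eta})^{p/2}\lesssim\delta.
$$

Suppose that $H\cap G\cap E_r$ occurs. Let $n$ be as in the definition of $H$, choose $x\in F_n$ with $|x|\le\delta\ell$, and put $j=L(n,0)\le6r$. There is $s'\le8r$ with $N_{s'}=j$. The first $j$ excursions cover the time interval $[0,n]$, so
$$
L^*(n)=L(n,x)\le j-Z_{s'}(x)\le j+h/2.
$$
In particular $j-1\ge2r$, and $N_s=j-1$ for some $s\in[r,8r]$. For this $s$ and all $y\ne0$,
$$
Z_s(y)=j-1-L(\tau_j^0,y)\ge j-1-L^*(n)\ge-h.
$$
Let $B=\{\Pi:Z(\Pi,y)\ge1\text{ for all }|y|\ge m\}$. Since $E_r$ is independent of $H$, Proposition \ref{P7} with $b=0$ yields
\begin{equation}\label{H}
\pr(H)\lesssim\delta+k^3\sup_{s\in[r,9r]}\pr(\Pi_s\in B)^{1-1/k}.
\end{equation}

To estimate $\pr(\Pi_s\in B)$ we move the starting point of the walk. For $z\ne0$ let $M_z$ be the number of excursions in $\Pi_s$ that visit $z$. By the Mecke formula \cite[Theorem 4.1]{LP},
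$$
\e[M_z;\,\Pi_s\in B]=s\int_{\{\xi(\omega,z)>0\}}\pr(\Pi_s+\delta_\omega\in B)\,\nu(d\omega).
$$
The domain of integration has measure $1/R(z)$. On it, delete the part of $\omega$ before the first visit to $z$. This can only increase $1-\xi(\omega,y)$. What remains is a walk started at $z$ and killed at $0$, so the resulting function of $y\ne0$ has the law of $b_{-z}$. Therefore $R(z)\e[M_z;\,\Pi_s\in B]\le s\,p_{-z}(s,m)$, and \eqref{count} gives
\begin{equation}\label{mecke}
\e\Big[\sum_{z\ne0}R(z)M_z;\ \Pi_s\in B\Big]\le sm.
\end{equation}
Put $t=\delta^\eta\ell$, and let $Y(\omega)\le2t$ be the number of sites of $[t,2t]$ visited by $\omega$. Proposition \ref{P4} shows that $\nu(Y)\gtrsim t/\rho(t)$ and $\nu(Y>0)\lesssim1/\rho(t)$. Hence $\nu(Y\ge c_1t)\ge c_1/\rho(t)$ for some constant $c_1>0$. If $\Pi_s$ contains an excursion with $Y\ge c_1t$, then the sum in \eqref{mecke} is $\gtrsim t\rho(t)$. By \eqref{potter}, $\delta^{-\kappa\eta}\lesssim r/\rho(t)\lesssim\delta^{-2\eta}$. Thus, for $s\in[r,9r]$,
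$$
\pr(\Pi_s\in B)\lesssim e^{-c_1r/\rho(t)}+\frac{rm}{t\rho(t)}\lesssim\delta^{1-4\eta}.
$$
Substituting this into \eqref{H} and using $\delta^{-1/k}=e^{1/3}$ completes the proof.
\end{proof}

Let $\gamma>1$. Choose $\gamma'\in(1,\gamma)$ and then $\eta$ with $\gamma'(1-5\eta)>1$. Apply Proposition \ref{P8} with $r=2^i$ and $\delta=i^{-\gamma'}$. Since $L^*(n)\le n+1$, the Borel--Cantelli lemma shows that, almost surely, for all large $n$,
\begin{equation}\label{dn}
d_n\gtrsim\rho^{-1}(L^*(n))(\log n)^{-\gamma'}.
\end{equation}
By \eqref{doob}, there is a constant $C_0$ such that the walk stays in $[-C_0c(n),C_0c(n)]$ up to time $n$ with probability at least $1/2$. On that event $L^*(n)\gtrsim n/c(n)\asymp\rho(c(n))$. Take $M=\lceil\log^2i\rceil$ disjoint blocks of length $\lfloor2^i/M\rfloor$ among the first $2^i$ steps, and apply this bound to each block. With probability at least $1-2^{-M}$ we obtain $L^*(2^i)\gtrsim\rho(c(2^i/M))$. The exceptional probabilities are summable, and $c(2^i/M)\gtrsim c(2^i)/M$. Hence, almost surely, for all large $n$,
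$$
\rho^{-1}(L^*(n))\gtrsim c(n)/(\log\log n)^2.
$$
Together with \eqref{dn}, this proves the theorem for $\gamma>1$.

For the remaining case we show that, for integers $n\ge1$ and $1\le m\le c(n)$,
\begin{equation}\label{lower}
P(n,m):=\pr\big(d_t\le m\text{ for some }t\in[n,2n+1]\big)\gtrsim m/c(n).
\end{equation}
The maximal local times accumulated during $[0,n]$ and during $[n+1,2n+1]$ are independent and identically distributed. So with probability at least $1/2$ the first is not smaller than the second. In that case some site of $F_{2n+1}$ is visited by time $n$. Indeed, otherwise $L^*(2n+1)$ would equal the second maximum, and then every site of $F_n$ would belong to $F_{2n+1}$, a contradiction. By \eqref{doob}, with probability at least $1/4$ there is such a site in $[-C_1c(n),C_1c(n)]$, for a suitable constant $C_1$.

Cover this range by $O(c(n)/m)$ intervals $I$ of $m$ consecutive integers, and let $T_I$ be the hitting time of $I$. Discarding the path before $T_I$ leaves the local times in $I$ unchanged and does not increase the others. So if $T_I\le n$ and $I$ meets $F_{2n+1}$, then the walk restarted at $T_I$ has, at time $2n+1-T_I$, a favourite within distance $m$ of its starting point. By the strong Markov property this has probability at most $P(n,m)$. Summing over $I$ gives \eqref{lower}.

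For large $i$ put
$$
n_i=(i!)^{15},\qquad t_i=\sum_{1\le j<i}(2n_j+1),\qquad\delta_i=\frac1{i\log i\log\log i},\qquad m_i=\lceil\delta_ic(n_i)\rceil.
$$
Consider the event in \eqref{lower}, with $n=n_i$ and $m=m_i$, for the walk restarted at time $t_i$. These events are independent and $\sum\delta_i=\infty$, so infinitely many of them occur. Since $t_i\lesssim n_{i-1}$ and $1/\alpha>1/3$, we have $c(n_i)/c(t_i)\gtrsim i^5$. By \eqref{doob} and the Borel--Cantelli lemma, $\max_{t\le t_i}|S_t|\le m_i$ for all large $i$. The path up to time $t_i$ thus adds local time only inside $[-m_i,m_i]$. Hence, for infinitely many $i$, there is $n\in[n_i,t_{i+1}]$ with $d_n\le2m_i$. For such $n$,
$$
\frac{d_n\log n}{c(n)}\lesssim\delta_i\,i\log i=\frac1{\log\log i}\to0.
$$
This proves the theorem for $\gamma\le1$.

It remains to deduce Corollary \ref{C3}. Theorem \ref{T2}, together with \eqref{doob} applied along powers of two, shows that almost surely, for all large $n$,
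$$
c(n)(\log n)^{-2}\le|x|\le c(n)(\log n)^2\quad\text{for all }x\in F_n.
$$
As $c(n_{i+1})/c(n_i)\gtrsim i^5$ and $\log n_i\asymp i\log i$, the sets $F_{n_i}$ are eventually pairwise disjoint. This gives the lower bound on $A_n$. Furthermore, $d_n>n^{1/3}$ eventually. So for large $N$ the sites of $[-N,N]$ can be favourites only before time $N^3$, and the second claim follows from Theorem \ref{T1}.

\end{document}
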